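# Beyond cube-root asymptotics: maximum likelihood estimation of a monotone function from clustered inspections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pointwise limit theory for monotone function estimators rests on representing the estimator, exactly or asymptotically, as the slope of the convex minorant of an explicit process. No such representation is available for the nonparametric maximum likelihood estimator (NPMLE) of a distribution function when subjects are inspected several times. We determine its pointwise behavior when inspections cluster, in the sense that the density of the gap $y$ between consecutive inspections grows like $y^{-\gamma}$ near zero. We treat every $\gamma\in(0,1)$, which is the whole range of integrable power singularities. The NPMLE converges at the rate $n^{1/(3-\gamma)}$, so every exponent between $1/3$ and $1/2$ occurs, and this rate matches a two-point lower bound. The limit is a maximum likelihood estimator on the whole line, computed from a Poisson process of intervals. Its law depends only on $\gamma$ and is neither Gaussian nor a scaled Chernoff distribution. The likelihood ratio statistic also has a nondegenerate limit that depends only on $\gamma$. We obtain confidence intervals that require no knowledge of $\gamma$.

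## 1 Introduction

### 1.1 Background

Since Grenander (1956) and Prakasa Rao (1969), estimation of a monotone function has been associated with the rate $n^{1/3}$ and with Chernoff's distribution. Westling and Carone (2020) gave a general explanation. They showed that this behavior follows, under mild conditions, whenever one differentiates the greatest convex minorant of an asymptotically linear estimator of a primitive, possibly after a data-dependent change of the domain. Other limits arise under long-range dependence (Anevski and Hössjer, 2006) or for data on a grid (Tang, Banerjee and Kosorok, 2012), but these are still slopes of convex minorants of explicit processes.

Turnbull's (1976) estimator for interval-censored data, one of the most widely used monotone estimators, lies outside this theory. With two or more inspections per subject, the log-likelihood contains terms $\log\{F(t)-F(s)\}$ that couple different values of $F$. The estimator is then defined only implicitly. Consistency, Hellinger rates and efficiency for smooth functionals are known under various conditions (Schick and Yu, 2000; van de Geer, 1996; Geskus and Groeneboom, 1999).

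Work on its pointwise behavior has followed the *working hypothesis* of Groeneboom and Wellner (1992), namely that the coupling is asymptotically negligible. Groeneboom (1996) proved this for two inspections that are at least a fixed distance apart, and obtained a Chernoff limit at rate $n^{1/3}$. For a gap density with a finite positive limit at zero, Groeneboom and Wellner conjectured a Chernoff limit at rate $(n\log n)^{1/3}$; see also Birgé (1999) and Groeneboom and Ketelaars (2011). Groeneboom (2025) describes the limit distribution as unknown in general. Pointwise inference has therefore often been based on a pseudo-likelihood that removes the coupling (Wellner and Zhang, 2000; Sen and Banerjee, 2007). At the other extreme, a positive fraction of exact observations restores root-$n$ asymptotics (Huang, 1999).

### 1.2 Contribution and organization of the article

We study the range between a bounded gap density and exact observation. It includes visits that occur in bursts, such as renewal processes with gamma gaps that are more dispersed than the exponential. We are not aware of any earlier pointwise limit theorem for the NPMLE in this range. We have three objectives:

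1. to find the exact pointwise rate of the NPMLE;
2. to construct its limit distribution and show that it is universal and different from Chernoff's;
3. to derive the consequences for inference.

The difficulty is that the coupling now acts on the scale of the estimation error. A window of length $\delta$ contains of the order of $n\delta^{3-\gamma}$ entire observed intervals. At $\delta=n^{-1/(3-\gamma)}$, each of them has a non-negligible and nonlinear effect. The local problem is therefore not quadratic, its noise is not Brownian, and its interactions have infinite range.

We replace the usual switch relation by two steps. First, we bound the error and its local averages by viewing the likelihood equations as a perturbed fractional Laplace equation. Second, we show that any two functions that satisfy these bounds, and nearly maximize the same local likelihood, must nearly coincide. The second step is quantitative enough to give tightness, existence of the limit and universality together. The maximum principle in the first step is in the spirit of Silvestre (2006), and the level-set iteration in the second goes back to De Giorgi (1957).

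Section 2 describes the model. Section 3 contains the rate and limit theorems, and Section 4 contains finer results. Section 5 treats examples and Section 6 concludes. All proofs are in the Appendix.

## 2 Maximum likelihood with clustered inspections

### 2.1 Statistical setup and definitions

An event time $X$ has distribution function $F_0$ on $[0,1]$. Inspection times $0<T_1<\dots<T_K<1$ are independent of $X$, and $K$ may be random with $EK<\infty$. The inspections cut $(0,1]$ into cells of the form $(s,t]$, and we observe the cell $I$ that contains $X$.

For a function $v$ and $I=(s,t]$, write $v(I):=v(t)-v(s)$ and $|I|:=t-s$. Given independent copies $I_1,\dots,I_n$, an NPMLE $F_n$ maximizes
$$\ell_n(F):=\sum_{i=1}^n\log F(I_i)$$
over distribution functions on $(0,1]$. We take $F_n$ to be a step function. Our results hold for every measurable choice of such a maximizer.

Let $\nu$ be the mean measure of the random collection of cells. Suppose that $\nu$ has density $h(s,t)$ on cells with $0<s<t<1$, density $h_0(t)$ on cells $(0,t]$ with $t<1$, and density $h_1(t)$ on cells $(t,1]$ with $t>0$. The following conditions are assumed throughout.

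**(A1)** $F_0$ has a density $f_0$ that is Lipschitz and positive on $[0,1]$.

**(A2)** $h(s,t)=c(s,t)(t-s)^{-\gamma}$, where $\gamma\in(0,1)$ and $c\ge0$ is Lipschitz on $\{0\le s\le t\le1\}$.

**(A3)** $h_0$ and $h_1$ are bounded and locally Lipschitz on $(0,1)$, the functions $t(1-t)|h_j'(t)|$ are essentially bounded, and $(1-t)h_0(t)+th_1(t)$ is bounded away from zero.

We fix $x\in(0,1)$ with $c(x,x)>0$, so clustering is required only near $x$, and we set
$$r_n:=\left[n\,c(x,x)\,f_0(x)^{\gamma-2}\right]^{1/(3-\gamma)}.$$

The limit is built from a Poisson process $\Pi$ of intervals $(s,t]\subset\mathbb R$ with intensity $(t-s)^{1-\gamma}\,ds\,dt$. Mark each interval with an independent point drawn uniformly from it. For $m\ge1$, retain the intervals of length at most $m$ whose mark lies in $(-m/2,m/2]$, and intersect them with this window. Let $G^{(m)}$ maximize $\sum\log G(I)$, summed over the resulting intervals, among non-decreasing right-continuous step functions with $G(\pm m/2)=\pm m/2$. We call $G^{(m)}$ the *canonical estimator*. It is a rescaled Turnbull estimator and can be computed by the usual algorithms.

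### 2.2 Examples

**Example 1: two inspections.** Here $K=2$, and $(T_1,T_2)$ has density $c(s,t)(t-s)^{-\gamma}$ with $c$ Lipschitz and positive on the closed triangle.

**Example 2: visits in bursts.** The inspections are the points in $(0,1)$ of a stationary renewal process whose gaps are gamma with shape $\alpha\in(0,1)$ and scale $\sigma$.

**Example 3: a closely followed subgroup.** With probability $\pi>0$, a subject follows Example 2. Otherwise the subject is inspected once, at a time with a Lipschitz density.

## 3 General results

We begin with bounds on the estimation error.

**Theorem 1 (Rates of convergence).**

1. *If $c(t,t)>0$ on a compact interval $J\subset(0,1)$, then $\sup_J|F_n-F_0|=O_P(n^{-1/(3-\gamma)+\varepsilon})$ for every $\varepsilon>0$.*
2. *If $\phi$ is Lipschitz, then $\int\phi F_n\,dt$ is an asymptotically linear estimator of $\int\phi F_0\,dt$, with a bounded influence function.*

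Every point of the line is covered by infinitely many intervals of $\Pi$, so the likelihood of $\Pi$ is not defined. Its maximizer can nevertheless be defined as a limit.

**Theorem 2 (Limit process).** *There is a non-decreasing right-continuous process $G_\gamma$ on $\mathbb R$ such that $G^{(m)}(z)\to G_\gamma(z)$ in probability as $m\to\infty$, for every $z$. The process $z\mapsto G_\gamma(z)-z$ is stationary.*

Put $Z_\gamma:=G_\gamma(0)$. The following is our main result.

**Theorem 3 (Convergence in distribution).** *Under (A1)–(A3),*
$$r_n\,[F_n(x)-F_0(x)]\ \xrightarrow{\ d\ }\ Z_\gamma .$$
*The Lévy distance between the two laws is $O(n^{-a'})$ for some $a'>0$ that depends only on $\gamma$.*

The number of inspections and the design away from $x$ thus have no effect on the limit.

## 4 Refined results

### 4.1 Properties of the limit distribution

**Theorem 4.** *The law of $Z_\gamma$ is symmetric and absolutely continuous, and all its moments are finite. There is a constant $C$ such that*
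$$P(|Z_\gamma|>y)\ge\exp(-Cy^{3-\gamma})\qquad\text{for all large }y.$$
*In particular, $Z_\gamma$ is not a multiple of a Chernoff variable.*

The last assertion holds because Chernoff's distribution has tails $\exp\{-(2/3+o(1))y^3\}$ (Groeneboom, 1989). The next result shows that the exponent $3-\gamma$ is exact.

**Theorem 5.** *As $y\to\infty$, $P(|Z_\gamma|>y)=\exp(-y^{3-\gamma+o(1)})$. Hence $Z_\gamma$ is not Gaussian, and no two of these laws agree up to scale.*

### 4.2 Likelihood ratio statistic

Let
$$D_n:=2\Big[\max_F\ell_n(F)-\max_{F:\,F(x)=F_0(x)}\ell_n(F)\Big].$$
With one inspection per subject, $D_n$ has a pivotal limit (Banerjee and Wellner, 2001). Under clustering, only the exponent $\gamma$ enters.

**Theorem 6.** *There is a random variable $\mathbb D_\gamma\in(0,\infty)$, whose law depends only on $\gamma$, such that $D_n\xrightarrow{d}\mathbb D_\gamma$.*

### 4.3 A lower bound

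**Theorem 7.** *There are $\epsilon>0$ and distribution functions $F_{1,n}\to F_0$, with $\frac12\le dF_{1,n}/dF_0\le\frac32$, such that every sequence of estimators $\hat\theta_n$ satisfies*
$$\liminf_n\ \max_{F\in\{F_0,F_{1,n}\}}P_F\big(r_n|\hat\theta_n-F(x)|>\epsilon\big)>0.$$
*This holds even if the law of the inspections is known and all inspection times are observed.*

As in the classical cube-root theory, the alternatives have bounded densities but are not uniformly smooth.

## 5 Applications of the general theory

In Example 1, $h_0(t)=\int_0^{1-t}c(t,t+y)y^{-\gamma}dy$. Thus $h_0(t)\asymp(1-t)^{1-\gamma}$ and $|h_0'(t)|\lesssim(1-t)^{-\gamma}$, with symmetric bounds for $h_1$. Condition (A3) follows, and the theorems apply at every interior point.

In Example 2, let $p$ and $\bar P$ be the density and survival function of a gap. Then $h(s,t)=p(t-s)/(\alpha\sigma)$ and $h_0(t)=h_1(1-t)=\bar P(t)/(\alpha\sigma)$. The conditions hold with $\gamma=1-\alpha$, and
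$$\left[\frac{n}{\Gamma(1+\alpha)\{\sigma f_0(x)\}^{1+\alpha}}\right]^{1/(2+\alpha)}[F_n(x)-F_0(x)]\ \xrightarrow{\ d\ }\ Z_{1-\alpha}.$$
For $\alpha=1/2$, the unsmoothed NPMLE converges at the rate $n^{2/5}$.

In Example 3, the same display holds with $n\pi$ in place of $n$. An arbitrarily small closely followed subgroup therefore determines both the rate and the limit.

Theorems 3 and 4 also justify the convex hull method of Kuchibhotla, Balakrishnan and Wasserman (2024). Split the sample into a fixed number $k\ge2$ of equal groups, compute the NPMLE at $x$ in each, and report the interval from the smallest value to the largest. Since $Z_\gamma$ is symmetric and has no atom, the coverage tends to $1-2^{1-k}$. The length is $O_P(n^{-1/(3-\gamma)})$, and none of $\gamma$, $c$ or $f_0$ has to be estimated.

## 6 Concluding remarks

Clustered inspections lead to a one-parameter family of limit laws for monotone maximum likelihood. Their rates and tail exponents fill the range between the Chernoff and Gaussian cases. The proof uses the concavity and order structure of the likelihood instead of a formula for its maximizer, and it may be useful for other implicitly defined monotone estimators.

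We have no closed form for $Z_\gamma$ or $\mathbb D_\gamma$. Our arguments do not cover the endpoints $\gamma=0$ and $\gamma=1$. Condition (A3) also excludes studies that end before the support of $F_0$ does; treating them would require a replacement for Lemma 1 below.

## References

Anevski, D. and Hössjer, O. (2006). A general asymptotic scheme for inference under order restrictions. *Ann. Statist.* 34.

Banerjee, M. and Wellner, J. A. (2001). Likelihood ratio tests for monotone functions. *Ann. Statist.* 29.

Birgé, L. (1999). Interval censoring: a nonasymptotic point of view. *Math. Methods Statist.* 8.

De Giorgi, E. (1957). Sulla differenziabilità e l'analiticità delle estremali degli integrali multipli regolari. *Mem. Accad. Sci. Torino* 3.

Erdős, L., Knowles, A. and Yau, H.-T. (2013). Averaging fluctuations in resolvents of random band matrices. *Ann. Henri Poincaré* 14.

Geskus, R. and Groeneboom, P. (1999). Asymptotically optimal estimation of smooth functionals for interval censoring, case 2. *Ann. Statist.* 27.

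Grenander, U. (1956). On the theory of mortality measurement, II. *Skand. Aktuarietidskr.* 39.

Groeneboom, P. (1989). Brownian motion with a parabolic drift and Airy functions. *Probab. Theory Related Fields* 81.

Groeneboom, P. (1996). Lectures on inverse problems. *Lecture Notes in Math.* 1648. Springer.

Groeneboom, P. (2025). Nonparametric least squares estimators for interval censoring. arXiv:2511.01103.

Groeneboom, P. and Ketelaars, T. (2011). Estimators for the interval censoring problem. *Electron. J. Stat.* 5.

Groeneboom, P. and Wellner, J. A. (1992). *Information Bounds and Nonparametric Maximum Likelihood Estimation.* Birkhäuser.

Huang, J. (1999). Asymptotic properties of nonparametric estimation based on partly interval-censored data. *Statist. Sinica* 9.

Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. *J. R. Stat. Soc. B* 86.

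Prakasa Rao, B. L. S. (1969). Estimation of a unimodal density. *Sankhyā A* 31.

Schick, A. and Yu, Q. (2000). Consistency of the GMLE with mixed case interval-censored data. *Scand. J. Statist.* 27.

Sen, B. and Banerjee, M. (2007). A pseudolikelihood method for analyzing interval censored data. *Biometrika* 94.

Silvestre, L. (2006). Hölder estimates for solutions of integro-differential equations like the fractional Laplace. *Indiana Univ. Math. J.* 55.

Stein, E. M. (1970). *Singular Integrals and Differentiability Properties of Functions.* Princeton University Press.

Talagrand, M. (1996). New concentration inequalities in product spaces. *Invent. Math.* 126.

Tang, R., Banerjee, M. and Kosorok, M. R. (2012). Likelihood based inference for current status data on a grid. *Ann. Statist.* 40.

Topkis, D. M. (1978). Minimizing a submodular function on a lattice. *Oper. Res.* 26.

Turnbull, B. W. (1976). The empirical distribution function with arbitrarily grouped, censored and truncated data. *J. R. Stat. Soc. B* 38.

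van de Geer, S. (1996). Rates of convergence for the maximum likelihood estimator in mixture models. *J. Nonparametr. Stat.* 6.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes.* Springer. Cited as VW.

Wellner, J. A. and Zhang, Y. (2000). Two estimators of the mean of a counting process with panel count data. *Ann. Statist.* 28.

Westling, T. and Carone, M. (2020). A unified study of nonparametric inference for monotone functions. *Ann. Statist.* 48. arXiv:1806.01928.

## Appendix

### Notation and likelihood equations

The time change $t\mapsto F_0(t)$ preserves (A2) and (A3), and it replaces $c(x,x)$ by $c(x,x)f_0(x)^{\gamma-2}$. We may therefore assume $F_0(t)=t$. The law of $I$ is then $P(dI)=|I|\,\nu(dI)$, and $\mathbb P_n$ denotes the empirical measure. Put
$$\delta:=n^{-1/(3-\gamma)},\qquad \rho:=(\log n)^{-3}.$$
Fix a compact interval $J_0\subset(0,1)$ on which $c(t,t)>0$ and whose interior contains the points under study.

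An event is *overwhelming* if its complement has probability $O(n^{-k})$ for every $k$. Following Erdős, Knowles and Yau (2013), we write $A\prec B$, or $A=O_\prec(B)$, if $\{|A|\le n^\varepsilon B\}$ is overwhelming for every $\varepsilon>0$. Our estimates are uniform in their deterministic parameters, so they hold simultaneously for polynomially many values of them. Random lengths will be rounded to powers of two.

Extend $c$ and $h$ symmetrically. Let $H(t,ds)$ be $h(t,s)\,ds$ together with atoms $h_0(t)$ at $0$ and $h_1(t)$ at $1$. The cells partition $(0,1]$, and each inspection ends one cell and begins another. Hence
$$\nu\{I\ni t\}=1,\qquad H(t,[0,t))=H(t,(t,1]).\tag{1}$$
For Lipschitz $\psi$ vanishing at $0$ and $1$, define
$$\mathcal L\psi(t):=\int\frac{\psi(t)-\psi(s)}{|t-s|}H(t,ds)=\int_0^1c(t,s)\frac{\psi(t)-\psi(s)}{|t-s|^{1+\gamma}}\,ds+\kappa(t)\psi(t),$$
where $\kappa(t):=h_0(t)/t+h_1(t)/(1-t)$. For bounded $v$ vanishing at $0$ and $1$, Fubini's theorem gives
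$$\int\frac{\psi(I)v(I)}{|I|}\,d\nu=\int_0^1v\,\mathcal L\psi\,dt.\tag{2}$$

To cover Theorem 6, we allow a fixed *tilt* $\mu\in\mathbb R$. Let $F=F_n^\mu$ be a step function that maximizes $\ell_n(F)+\mu r_nF(x)$, and put
$$u(t):=F(t)-t,\qquad \Lambda(t):=\mathbb P_n\frac{1\{t\in I\}}{F(I)}.$$
Differentiating toward a point mass shows that $\Lambda(t)+(\mu r_n/n)1\{t\le x\}$ is maximal at every jump of $F$, with maximum $1+\mu r_nF(x)/n$. In particular,
$$\Lambda\le1+C\delta^{2-\gamma}\ \text{ everywhere},\qquad \Lambda\ge1-C\delta^{2-\gamma}\ \text{ at jumps of }F.\tag{3}$$
All constants are uniform for bounded $\mu$.

Each observed interval gives two *edges* $(t,s)$, namely its endpoints in either order. Let $\mathbb N_n$ give mass $1/n$ to each edge. Its mean on $\{0<t<1\}$ is $|t-s|H(t,ds)\,dt$. Superscripts $\le y$ and $>y$ restrict a sum to intervals of those lengths. For $W=[t_1,t_2)$, set
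$$S^{>y}(W):=\Lambda^{>y}(t_1)-\Lambda^{>y}(t_2),\qquad \xi^{>y}(W):=\int_{t\in W,\,|t-s|>y}\frac{d\mathbb N_n}{t-s}.$$
Only intervals with an endpoint in $W$ contribute to $S^{>y}(W)$, and
$$S^{>y}(W)=\int_{t\in W,\,|t-s|>y}\frac{d\mathbb N_n}{F(t)-F(s)}=\xi^{>y}(W)+\int_{t\in W,\,|t-s|>y}\frac{u(s)-u(t)}{|t-s|\,|F(t)-F(s)|}\,d\mathbb N_n.\tag{4}$$

### Four preliminary lemmas

Write $\|\phi\|_{\rm Lip}:=\|\phi\|_\infty+\|\phi'\|_\infty$. The first lemma follows the truncation approach of Geskus and Groeneboom (1999).

**Lemma 1.** *For every Lipschitz $\phi$ there is $\psi$ with $\psi(0)=\psi(1)=0$, $\mathcal L\psi=\phi$ on $(0,1)$, and $\|\psi\|_{\rm Lip}\le C\|\phi\|_{\rm Lip}$.*

*Proof.* Assume $\|\phi\|_{\rm Lip}\le1$ and put $p(t):=t(1-t)$. By (A3), $\kappa\asymp1/p$ and $|\kappa'|\lesssim1/p^2$. Define $\mathcal L_\sigma$ by replacing the kernel of $\mathcal L$ with $k_\sigma(t,s):=c(t,s)(|t-s|\vee\sigma)^{-1-\gamma}$. The map
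$$v\mapsto\frac{\phi+\int k_\sigma(\cdot,s)v(s)\,ds}{\kappa+\int k_\sigma(\cdot,s)\,ds}$$
is an order-preserving contraction in the supremum norm. Its fixed point $\psi$ is Lipschitz and solves $\mathcal L_\sigma\psi=\phi$. The same contraction shows that a bounded $v$ with $\mathcal L_\sigma v\ge0$ is nonnegative.

By (1), $\mathcal Lp(t)=\int|t-s|H(t,ds)$. This is bounded away from zero. Indeed, each side of $t$ has $H$-mass at least $h_0(t)\vee h_1(t)$, and on the longer side only $O(\epsilon^{1-\gamma})$ of this mass lies within $\epsilon$ of $t$. Since $|\mathcal L_\sigma p-\mathcal Lp|\lesssim\sigma^{1-\gamma}$, comparison gives $|\psi|\le Cp$ for small $\sigma$.

Substitute $s=t+y$ in the equation and differentiate in $t$. Almost everywhere,
$$|\mathcal L_\sigma\psi'|\le1+|\kappa'\psi|+C|\psi|p^{-1-\gamma}+C\int_0^1\frac{|\psi(t)-\psi(s)|}{|t-s|^{1+\gamma}}\,ds.$$
The last integral is $O(\epsilon^{1-\gamma}\|\psi'\|_\infty+\epsilon^{-\gamma})$ for any $\epsilon>0$. For a small fixed $\epsilon$, we obtain $|\mathcal L_\sigma\psi'|\le\kappa(C+\frac12\|\psi'\|_\infty)$. Since $\mathcal L_\sigma1=\kappa$, comparison gives $\|\psi'\|_\infty\le2C$. Now let $\sigma\to0$, using the Arzelà–Ascoli theorem and dominated convergence. ∎

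Next, define
$$e(I):=\frac{u(I)}{F(I)+|I|},\qquad q:=\frac{2e^2}{1+e}\ge0,\qquad d_B^2:=\int_{I\subset B}\frac{u(I)^2}{F(I)+|I|}\,d\nu.$$
The entropy argument in the following proof adapts that of van de Geer (1996).

**Lemma 2.**

*(a) Let $B$ be either $(0,1]$ or an interval with closure in $(0,1)$ and $|B|\ge\delta$. Let $g_0(I)$ be deterministic, bounded by one, and zero unless $I\subset B$. On the event $F(B)\le2|B|$, simultaneously for $g=g_0$ and all $g=g_01\{t\in I\}$,*
$$\mathbb P_n\frac{g|I|}{F(I)}-\mathbb P_ng+\int g\,u(I)\,d\nu\ \prec\ d_B^2+\mathbb P_n(|g|q)+|B|\delta^{2-\gamma}.$$

*(b) We have $d_{(0,1]}^2+\mathbb P_nq+\int_0^1|1-\Lambda|\prec\delta^{2-\gamma}$. Moreover, $\|u\|_2\prec\delta^{1-\gamma/2}$ and $\|u\|_\infty\prec\delta^{1/3}$.*

*(c) For deterministic $\phi$, with $\psi$ as in Lemma 1,*
$$\int\phi u\,dt=(\mathbb P_n-P)\frac{\psi(I)}{|I|}+O_\prec(\|\phi\|_{\rm Lip}\delta^{2-\gamma})\ \prec\ \|\phi\|_{\rm Lip}\,n^{-1/2}.$$

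*Proof.* Consider the class of products $ge$ as $F$ ranges over all distribution functions with $F(B)\le2|B|$. For $\sigma\le|B|$, put $\epsilon^2:=|B|\sigma^{2-\gamma}$. Then
$$P(I\subset B,\ |I|\le\sigma)\lesssim\epsilon^2,\qquad \int_{I\subset B,\,|I|>\sigma}|I|^{-1}d\nu\lesssim|B|\sigma^{-\gamma}.$$
On the short intervals, bracket $e$ by $\pm1$. On the others, $e$ is an increasing function of $F(I)$ with derivative at most $2/|I|$. Monotone functions with values in $[0,1]$ have $L_2$ bracketing entropy $O(1/\epsilon)$ under every probability measure (VW, Theorem 2.7.5). It follows that the $L_2(P)$ bracketing entropy of our class at radius $C\epsilon$ is $O(|B|/\sigma+\log(1/\epsilon))$. The logarithm accounts for the parameter $t$.

As a function of $\epsilon$, $|B|/\sigma$ is proportional to $\epsilon^{-2/(2-\gamma)}$, and $2/(2-\gamma)<2$. It equals $n\epsilon^2$ at $\sigma=\delta$. Hence, for $\epsilon^2\ge n^\varepsilon|B|\delta^{2-\gamma}$, the bracketing maximal inequality (VW, Lemma 3.4.2) gives
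$$E\sup_{P(ge)^2\le\epsilon^2}|(\mathbb P_n-P)ge|=o(\epsilon^2).$$
By Talagrand's (1996) inequality, this supremum exceeds $\epsilon^2/16$ with probability at most $C\exp(-n\epsilon^2/C)$. Sum over dyadic $\epsilon$ and use $P(ge)^2\le d_B^2$ to obtain
$$|(\mathbb P_n-P)ge|\le\tfrac14d_B^2+O_\prec(|B|\delta^{2-\gamma}).\tag{5}$$
Part (a) follows from (5) and the identities
$$\frac{|I|}{F(I)}=1-2e+q,\qquad 2e|I|=u(I)-\frac{u(I)^2}{F(I)+|I|}.$$

For (b), take $B=(0,1]$. Since $\int u(I)\,d\nu=0$ and $\int_0^1\Lambda=\mathbb P_n[|I|/F(I)]$, the same identities give
$$\int_0^1(1-\Lambda)+\mathbb P_nq+d_B^2=2(\mathbb P_n-P)e.$$
The first claim follows from (3) and (5). Also $\|u\|_2^2\lesssim\int u^2(h_0+h_1)\le2d_B^2$. Monotonicity of $F$ gives $\|u\|_\infty^3\le3\|u\|_2^2$.

For (c), apply (a) and (b) to a multiple of $g=\psi(I)/|I|$. We have $Pg=0$ and $\mathbb P_n[\psi(I)/F(I)]=\int(\Lambda-1)\psi'$. Now use (2), Hoeffding's inequality and $\delta^{2-\gamma}\le n^{-1/2}$. ∎

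**Lemma 3.** *Let $\delta\le w\le y\le\rho$. Simultaneously for all intervals $W\subset J_0$ of length at most $w$,*
$$\xi^{>y}(W)\prec(wy^{-\gamma}/n)^{1/2}+wy^{2-\gamma},\tag{6}$$
$$\int_{t\in W,\,|t-s|>y}\frac{d\mathbb N_n}{|t-s|^2}\prec wy^{-\gamma},\quad \int_{t\in W,\,|t-s|>y}\frac{d\mathbb N_n}{|t-s|}\prec w,\quad \int_{t\in W}|u(s)|\,d\mathbb N_n\prec w\delta^{1-\gamma/2},\tag{7}$$
$$\int_W\Lambda^{\le y}\,dF\le\mathbb P_n\{|I|\le y,\ I\cap W\ne\emptyset\}\prec y^{3-\gamma}.\tag{8}$$
*If in addition $|u|\le M\le y/4$ within distance $\rho$ of $W$, then*
$$S^{>y}(W)\prec(wy^{-\gamma}/n)^{1/2}+w\big(y^{2-\gamma}+My^{-\gamma}+\delta^{1-\gamma/2}\big).\tag{9}$$
*These bounds also hold for any distribution function within $O_\prec(\delta)$ of $F$.*

*Proof.* By (1) and the Lipschitz property of $c$, the mean of $\xi^{>y}(W)$ is $O(wy^{2-\gamma})$. Its variance is $O(wy^{-\gamma}/n)$, and its summands are bounded by $1/(ny)\le(wy^{-\gamma}/n)^{1/2}$. Bernstein's inequality gives (6) for endpoints on a grid of mesh $n^{-2}$. Each grid cell in $J_0$ contains $O_\prec(1)$ observed endpoints, which extends (6) to all $W$.

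Binomial tail bounds give $\mathbb N_n\{t\in W,|t-s|\le z\}\prec wz^{2-\gamma}$ for $z\ge w$. Dyadic summation gives the first two bounds in (7). The same count, applied to a window of length $3y$, gives the last bound in (8). The first inequality in (8) holds because an interval contributes at most $1/n$ to the integral.

Partition $(0,1)$ into equal cells $B$ of length comparable to $\delta$. Then $\mathbb N_n(W\times B)\prec w\delta$ and $\sum_B\sup_B|u|\lesssim\|u\|_1/\delta+1$. Since $u(0)=u(1)=0$, Lemma 2(b) completes (7).

Under the hypothesis of (9), every edge in (4) has $|F(t)-F(s)|\ge|t-s|/2$. For edges longer than $\rho$, this follows from Lemma 2(b). Split the integral in (4) at length $\rho$ and use (6) and (7). Only bounds on $u$ were used, which proves the final statement. ∎

Let $\eta$ be a smooth even probability density supported in $[-1,1]$. Put $\eta_b:=b^{-1}\eta(\cdot/b)$ and $b_*:=\delta^{(1-\gamma)/8}$. The next lemma shows that local averages of the error are much smaller than its local supremum.

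**Lemma 4.** *Let $\delta\le M\le b\le b_*$. Simultaneously for all $z$ such that $[z-7\rho,z+7\rho]\subset J_0$ and $|u|\le M$ on this interval,*
$$u*\eta_b(z)\prec M\left[(M/b)^{(1-\gamma)/2}+b_*^\gamma\right].$$

*Proof.* It suffices to consider $z$ on a grid of mesh $n^{-2}$. Put $w:=4M$, and for $|t-z|\le\rho$ put $g_t(I):=1\{t\in I,|I|>w\}/|I|$.

*Step 1: a linear equation.* The interval $(t-w,t]$ has $F$-mass at least $w/2$. By (8), it contains a jump $\tau$ with $\Lambda^{\le w}(\tau)\prec M^{2-\gamma}$. Applying (3) at $\tau$ and (9) to $[\tau,t)$ gives
$$\Lambda^{>w}(t)=1+O_\prec(M^{2-\gamma}).$$

Now split the intervals that contain $t$ by length. For $y=2^jw<\rho$, those with $y<|I|\le2y\wedge\rho$ lie in an interval $B$ of length $5y$, which can be taken from a fixed grid. For this $B$ we have $F(B)\le2|B|$ and
$$d_B^2\lesssim\int_{I\subset B}\min(M,M^2/|I|)\,d\nu\lesssim yM^{2-\gamma}.$$
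By (8), these intervals contribute $O_\prec((M/y)^2y^{3-\gamma})=O_\prec(yM^{2-\gamma})$ to $\mathbb P_nq$. Apply Lemma 2(a) to $yg_t$ on each of these ranges of lengths. For lengths above $\rho$, apply it to $\rho g_t$ with $B=(0,1]$. Summing gives
$$\Lambda^{>w}(t)=\mathbb P_ng_t-\int g_t\,u(I)\,d\nu+O_\prec(M^{2-\gamma}).$$
By (1), $Pg_t=1-O(M^{2-\gamma})$. Also, $\int_{I\ni t,\,|I|\le w}|u(I)|\,|I|^{-1}d\nu\lesssim M^{2-\gamma}$. Therefore
$$\int_{I\ni t}\frac{u(I)}{|I|}\,d\nu=(\mathbb P_n-P)g_t+O_\prec(M^{2-\gamma}).$$
Let $\psi$ be smooth and supported within $\rho$ of $z$. Integrating against $\psi'(t)$ and using (2) gives
$$\int u\,\mathcal L\psi=(\mathbb P_n-P)\frac{\psi(I)1\{|I|>w\}}{|I|}+O_\prec(M^{2-\gamma}\|\psi'\|_1).\tag{10}$$

*Step 2: choice of $\psi$.* Let $\mathcal L_0v(t):=\int_{\mathbb R}[v(t)-v(s)]|t-s|^{-1-\gamma}ds$. For a suitable constant $C_\gamma$, the Riesz kernel $k(t):=C_\gamma|t|^{\gamma-1}$ satisfies $\mathcal L_0(k*\eta_b)=\eta_b$ (Stein, 1970, Chapter V, §1). Put $\psi_0:=k*(\eta_b-\eta_{b_*})(\cdot-z)$. Let $\psi$ be $\psi_0$ multiplied by a smooth cutoff that equals one within $\rho/2$ of $z$ and vanishes beyond distance $\rho$.

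For $j=0,1$, we have $|(k*\eta_b)^{(j)}(t)|\lesssim(b+|t|)^{\gamma-1-j}$. Since $\eta$ is even, $|\psi_0^{(j)}(z+t)|\lesssim b_*^2|t|^{\gamma-3-j}$ for $|t|\ge2b_*$. Hence
$$\|\psi\|_\infty+\|\psi'\|_1\lesssim b^{\gamma-1},\qquad \|\psi\|_1\lesssim b_*^\gamma,\qquad \|\mathcal L_0(\psi-\psi_0)\|_\infty\prec b_*^2.$$
It follows that $P[\psi(I)/|I|]^2\lesssim\int\psi\mathcal L_0\psi+\|\psi\|_2^2\lesssim b^{\gamma-1}$. By Bernstein's inequality, the right side of (10) is
$$O_\prec\big((b^{\gamma-1}/n)^{1/2}+M^{2-\gamma}b^{\gamma-1}\big)=O_\prec\big(M(M/b)^{(1-\gamma)/2}\big).$$

For the left side, take a smooth cutoff $\chi$ that equals one within $2\rho$ of $z$ and vanishes beyond distance $3\rho$. Since $c$ is Lipschitz and $|t|^{-\gamma}$ is locally integrable, the function $\chi(t)[\mathcal L\psi(t)-c(t,t)\mathcal L_0\psi(t)]$ has $L_1$ norm $O(\|\psi\|_1)$. Thus
$$\int u\chi\,\mathcal L\psi=c(z,z)\,[u*\eta_b(z)-u*\eta_{b_*}(z)]+O_\prec(Mb_*^\gamma).$$
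The function $(1-\chi)\mathcal L\psi$ has Lipschitz norm $O_\prec(1)$, because it vanishes within distance $\rho$ of the support of $\psi$. By Lemma 2(c), both $\int u(1-\chi)\mathcal L\psi$ and $u*\eta_{b_*}(z)$ are $O_\prec(b_*^{-2}n^{-1/2})=O_\prec(\delta b_*^2)$. This completes the proof. ∎

### Proof of Theorem 1

Part 2 is Lemma 2(c). For part 1, we show that $\sup_J|u|\prec\delta$ for every fixed tilt. Let $\omega:=n^\varepsilon$ with $\varepsilon$ small, and suppose that $\sup_J|u|>\omega^{2+3/(1-\gamma)}\delta$. We derive a contradiction on an overwhelming event.

*Step 1: a near maximum.* Put $\lambda:=\log^2n$. Choose $z$ that maximizes $|u(t)|\exp\{-\lambda\,{\rm dist}(t,J)\}$ up to a factor $1+\delta$, and put $M:=|u(z)|$. Then ${\rm dist}(z,J)\le1/\log n$ and $M\prec\delta^{1/3}$. Moreover,
$$|u(s)|\le M+2\delta+2\lambda M|s-z|\le2M\qquad\text{for }|s-z|\le8\rho.\tag{11}$$
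We treat the case $u(z)=M$. The other case is obtained by exchanging left and right.

Choose powers of two $w$ and $b$ within a factor two of $M\omega^{-3/(1-\gamma)}$ and $M\omega$, respectively. Then $w\ge\omega\delta$. Lemma 4 gives $|u*\eta_b(z+3b)|\le M/4$, so $u(s_0)\le M/4$ for some $s_0\in[z+2b,z+4b]$. By monotonicity of $F$, we have $u\le M/2$ on $B:=[s_0-M/4,s_0]$.

*Step 2: a lower bound on the score.* By (11), $F(z)-F(z-w)\ge w/2$. The quantiles of $F$ at levels in $(F(z)-w/2,F(z)]$ are therefore jumps in $(z-w,z]$. Averaging over these levels and using (8), we find such a jump $\tau$ with $\Lambda^{\le8w}(\tau)\prec w^{2-\gamma}$. On $W:=[\tau,\tau+w)$ we have $u\ge M-2w$. By (3),
$$S^{>8w}(W)\ge-O_\prec(w^{2-\gamma}).\tag{12}$$

*Step 3: an upper bound on the score.* We use (4). By (6), $\xi^{>8w}(W)\prec w^{2-\gamma}$. For $t\in W$ and $8w<|t-s|\le\rho$, (11) gives
$$u(s)-u(t)\le3w+2\lambda M|t-s|\le|t-s|/2.$$
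Whenever the integrand in (4) is positive on this range, it is therefore at most $6w|t-s|^{-2}+4\lambda M|t-s|^{-1}$. By (7), these positive terms, together with all edges longer than $\rho$, contribute $O_\prec(w^{2-\gamma}+wM)$.

On $W\times B$, the integrand is at most $-M/(Cb^2)$. This rectangle contains a dyadic grid rectangle with comparable sides, whose expected count is at least of order $\omega$. Hence $\mathbb N_n(W\times B)\gtrsim wMb^{1-\gamma}$ on an overwhelming event.

Comparison with (12) gives $wM^2b^{-1-\gamma}\prec w^{2-\gamma}+wM$. After division by $wM^{1-\gamma}$, this reads
$$\omega^{-1-\gamma}\prec\omega^{-3}+M^\gamma.$$
This is impossible when $\varepsilon$ is small enough. ∎

### Stability of the local likelihood problem

Put $\theta:=\gamma(1-\gamma)/20$. For large $R$, let $R_*:=R^{20/\gamma}$. Given a family of intervals, call a member *relevant* if its length is at most $R_*$ and its closure meets $[-R^2,R^2]$.

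A non-decreasing right-continuous step function $G$ on $[-2R_*,2R_*]$ is *$R$-admissible*, for this family and the tilt $\mu$, if $G(I)>0$ for every relevant $I$ and the following conditions hold.

(i) $|G(z)-z|\le R^\theta$ for $|z|\le2R_*$.

(ii) $|G*\eta_R(z)-z|\le R^{-\theta}/4$ for $|z|\le R^2$.

(iii) For every point $z$ and every jump $\tau$ of $G$ in $[-R^2,R^2]$, we have $\Lambda_G(z)\le\Lambda_G(\tau)+R^{-4}$, where
$$\Lambda_G(z):=\mu1\{z\le0\}+\sum_{I\text{ relevant}}\frac{1\{z\in I\}}{G(I)}.$$

Rescale the observed intervals by $t\mapsto r_n(t-x)$, and put $G_n^\mu(z):=r_n[F_n^\mu(x+z/r_n)-x]$.

**Lemma 5.** *For every sufficiently small $a>0$, depending only on $\gamma$, and $n^{a/4}\le R\le n^a$, the function $G_n^\mu$ is $R$-admissible for the rescaled sample on an overwhelming event. Condition (iii) holds with $R^{-5}$ in place of $R^{-4}$. The same is true if $r_n$ is replaced by a comparable sequence or $x$ by a sequence tending to $x$.*

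*Proof.* Condition (i) follows from the preceding proof. Condition (ii) follows from Lemma 4 with $M=n^\varepsilon\delta$ and $b=R/r_n$.

The exact likelihood equations give (iii) with no error when all intervals are included. Omitting those longer than $R_*$ changes each difference by $(n/r_n)S^{>y}(W)$, where $y=R_*/r_n$ and $|W|\le2R^2/r_n$. By (9), this is
$$O_\prec\big(RR_*^{-\gamma/2}+R^2(\delta R_*^2+R_*^{-\gamma}+\delta^{\gamma/2})\big)=O_\prec(R^{-9})$$
for small $a$. ∎

Call $G$ and $G'$ *$\epsilon$-close* on a set if $G(z)\le G'(z+\epsilon)+\epsilon$ and $G'(z)\le G(z+\epsilon)+\epsilon$ for all $z$ in that set.

**Lemma 6.** *For large $R$, with probability at least $1-e^{-R}$, any two functions that are $R$-admissible for $\Pi$ with the same tilt are $CR^{-\theta}$-close on $[-R/2,R/2]$.*

*Proof.* Put
$$\epsilon:=R^{-\theta},\qquad R_1:=R^{1+7\theta/\gamma},\qquad \beta:=2R^\theta/R_1,\qquad k:=\lceil CR_1/\epsilon\rceil.$$

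*Step 1: a counting bound.* Let $\mathbb N$ count the edges of the relevant intervals of $\Pi$, and let $\bar{\mathbb N}$ be its mean. Fix a weight $0\le g\le1$. With probability at least $1-e^{-k}$, for all $A,B\subset[-2R_*,2R_*]$ that are unions of at most $k+1$ intervals,
$$\tfrac12\bar{\mathbb N}(g1_{A\times B})-k\log^2R\le\mathbb N(g1_{A\times B})\le2\bar{\mathbb N}(g1_{A\times B})+k\log^2R.\tag{13}$$
To see this, round $A$ and $B$ inward and outward to a grid of mesh $R_*^{-3}$. This changes the mean by $O(k)$, and there are $R^{O(k)}$ rounded pairs. A Poisson sum $Y$ with terms in $[0,2]$ lies outside $[EY/2-y,\,2EY+y]$ with probability at most $2e^{-y/C}$. A union bound gives (13). We use it for two weights below.

*Step 2: a variational inequality.* Let $G$ and $G'$ be admissible. Define
$$v:=G-G',\qquad \zeta:=\min\{\beta(|G'|-2R)_+,\,2R^\theta\},\qquad \tilde v:=v-\zeta.$$
By (i), $\zeta=0$ on $[-R,R]$, and $\tilde v\le0$ outside $[-2R_1,2R_1]$. The function $G'+\zeta$ is non-decreasing. Thus $\tilde v$ jumps upward only at jumps of $G$ and downward only at jumps of $G'$. Its total variation on $[-2R_1,2R_1]$ is $O(R_1)$.

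Total variation is the integral of the number of level crossings. For each $j\ge1$, we can therefore choose $a_j\in[(2j-1)\epsilon,2j\epsilon]$ such that $A_j:=\{\tilde v>a_j\}$ has at most $k$ components. Put $\varphi:=\min\{(\tilde v-a_j)_+,\epsilon\}$. This function vanishes outside $A_j$ and equals $\epsilon$ on $A_{j+1}$.

For $a>0$, each component of $\{\tilde v>a\}$ has the form $[\tau,\tau')$, with $\tau$ a jump of $G$ and $\tau'$ a jump of $G'$. By (iii),
$$[\Lambda_{G'}(\tau)-\Lambda_{G'}(\tau')]-[\Lambda_G(\tau)-\Lambda_G(\tau')]\le2R^{-4},$$
and the tilts cancel. For $I=(s,t]$, note that $1\{\tau\in I\}-1\{\tau'\in I\}=1_{[\tau,\tau')}(t)-1_{[\tau,\tau')}(s)$. Summing over components and integrating over $a\in(a_j,a_j+\epsilon)$ gives
$$\sum_IT(I)\le R^{-2},\qquad T(I):=\frac{\varphi(I)v(I)}{G(I)G'(I)}.\tag{14}$$

*Step 3: negative terms.* We always have $\varphi(I)\tilde v(I)\ge0$ and $|\varphi(I)|\le|\tilde v(I)|$. If $T(I)<0$, then $v(I)$ and $\tilde v(I)$ have opposite signs, so
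$$|v(I)|+|\tilde v(I)|=|\zeta(I)|\le\beta\min\{G'(I),R_1\}.$$
In particular, $G(I)\ge G'(I)/2$. Using (i),
$$|T(I)|\le2\,[\zeta(I)/G'(I)]^2\le C\beta^2\min(1,R_1/|I|)^2.$$
This bound needs no lower bound on the masses of short intervals. Such an $I$ has an endpoint in $A_j$. By (13), the negative terms therefore have total size at most
$$C\beta^2\big(R_1^{2-\gamma}|A_j|+k\log^2R\big).$$

*Step 4: positive terms.* Suppose $I=(s,t]$ has $s\in A_{j+1}$, $t\notin A_j$ and $R\le|I|\le3R$. Then $\varphi(I)=-\epsilon$, $\tilde v(I)\le-\epsilon$ and $|\zeta(I)|\le4\beta R\le\epsilon/2$. Hence $T(I)\ge\epsilon^2/(32R^2)$.

By (ii), $v*\eta_R(s+2R)\le\epsilon/2$. On the other hand, $v>\epsilon$ on $A_j$ and $v\ge-2/\epsilon$ everywhere. Thus $[s+R,s+3R]\setminus A_j$ has measure at least $\epsilon^2R/C$. By (13), the number of such intervals is at least
$$\epsilon^2R^{2-\gamma}|A_{j+1}|/C-k\log^2R.$$

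*Step 5: iteration.* Insert these bounds in (14). Since $\beta\le1/R$ and $\beta^2R_1^{2-\gamma}=4R^{-\gamma-5\theta}$, we obtain
$$|A_{j+1}|\le CR^{-\theta}|A_j|+CR^{\gamma-1+5\theta+7\theta/\gamma}\log^2R\le CR^{-\theta}|A_j|+R^{-(1-\gamma)/3}.$$
As $|A_1|\le R^2$, we have $|A_j|<\epsilon$ for $j=\lceil3/\theta\rceil$. Given $|z|\le R/2$, choose $z'\in[z,z+\epsilon]\setminus A_j$. Then
$$G(z)\le G(z')\le G'(z')+2j\epsilon\le G'(z+\epsilon)+2j\epsilon.$$
Exchanging $G$ and $G'$ completes the proof. ∎

### Proof of Theorems 2 and 3

The number $n$ of intervals used by $G^{(m)}$ is Poisson with mean $m^{3-\gamma}/(2-\gamma)$. Given $n$, and after rescaling the window to $(0,1]$, they form a sample from our model. In this model $F_0$ is uniform and the inspections form a stationary renewal process with gap density $(1-\gamma)y^{-\gamma}$ on $(0,1)$. Thus
$$c\equiv2-\gamma,\qquad h_0(t)=h_1(1-t)=\frac{2-\gamma}{1-\gamma}(1-t^{1-\gamma}),$$
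and (A1)–(A3) hold. Lemma 5 therefore applies to the canonical estimator and its tilted versions. Its relevant intervals are exactly those of $\Pi$.

Fix a small $a$. For $R=2^j$, define $m_j$ by $m_j^{(3-\gamma)a/2}=R$. With probability $1-O(R^{-k})$ for every $k$, the tilted canonical estimator of size $m_j$ is both $R$-admissible and $2R$-admissible. By Lemma 6, consecutive estimators are then $CR^{-\theta}$-close on $[-R/2,R/2]$.

These errors and failure probabilities are summable. The estimators therefore converge almost surely, in the Lévy sense on compact sets, to a finite non-decreasing right-continuous function $G_\gamma^\mu$. Put $G_\gamma:=G_\gamma^0$. Summing the errors also shows that, for dyadic $R$ and with probability $1-O(R^{-k})$ for every $k$,
$$\text{every }R\text{-admissible function is }CR^{-\theta}\text{-close to }G_\gamma^\mu\text{ on }[-R/4,R/4].\tag{15}$$
With the same probability, $|G_\gamma^\mu(z)-z|\le2R^\theta$ for $|z|\le R/8$. Hence $Z_\gamma$ has all moments, and almost surely
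$$G_\gamma^\mu(z)-z=O(|z|^\theta)\qquad\text{as }|z|\to\infty.\tag{16}$$

For fixed $z$, Lemma 5 shows that $G^{(m_j)}(z+\cdot)-z$ is admissible for $\Pi-z$, which has the law of $\Pi$. By (15), the limit constructed from $\Pi-z$ equals $G_\gamma(z+\cdot)-z$. This proves stationarity. A monotone function has countably many jumps, so stationarity implies that $G_\gamma$ is almost surely continuous at each fixed point. Applying (15) to $G^{(m)}$ for general $m$ proves Theorem 2.

Now consider any model satisfying (A1)–(A3), and choose a dyadic $R\asymp n^{a/2}$. The rescaled intervals contained in $[-2R_*,2R_*]$ form a binomial point process. Its intensity is $1+O(R_*\delta)$ times that of $\Pi$, and its total mass is $O(R_*^3)$. It can therefore be coupled to agree with $\Pi$ there, except with probability $O(R_*^4\delta+R_*^6/n)$. This is polynomially small if $a$ is small.

By Lemma 5 and (15), outside an event of polynomially small probability,
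$$G_\gamma(-\epsilon)-\epsilon\le G_n^0(0)\le G_\gamma(\epsilon)+\epsilon,\qquad \epsilon:=CR^{-\theta}.$$
By stationarity, the outer terms are distributed as $Z_\gamma-2\epsilon$ and $Z_\gamma+2\epsilon$. This proves Theorem 3. ∎

### Proof of Theorem 4

We keep this coupling and work in rescaled coordinates. From now on, $\Lambda$ and $S$ are unnormalized sums, and $\mathbb N$ counts all edges of $\Pi$. The sum $\xi^{>y}$ is defined for $\Pi$ by truncating lengths and passing to the limit. Left and right endpoints have the same intensity, so Doob's inequality gives $L_2$ convergence uniformly over intervals $W$ in a bounded set. It also gives $E\sup_{W\subset[-4y,4y]}\xi^{>y}(W)^2\lesssim y^{1-\gamma}$.

For fixed $y\ge1$ and $G=G_n^\mu$, let $E_y$ be the event
$$|G(z)-z|\le\frac y{20}\Big(1+\frac{|z|}y\Big)^{\gamma/2}\qquad\text{for all }|z|\le R/8.$$
By (15) and (16), $\liminf_nP(E_y)\to1$ as $y\to\infty$. On $E_y$, use (4) for lengths up to $R/9$ and (9) for larger lengths. Uniformly in $W\subset[-4y,4y]$, this gives
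$$|S^{>y}(W)-\xi^{>y}(W)|\le Y_y(W)+o_P(1),\qquad Y_y(W):=y^{1-\gamma/2}\int_{t\in W,\,|t-s|>y}\frac{d\mathbb N}{|t-s|^{2-\gamma/2}}.\tag{17}$$
Here $EY_y(W)\lesssim|W|y^{1-\gamma}$.

On $E_y$, every interval $B=(z,z+y]\subset[-4y,4y]$ satisfies $y/2\le G(B)\le2y$. Let $k_B$ count the intervals of $\Pi$ of length at most $y$ that meet $B$. As in (8), $B$ contains a jump $\tau$ with
$$\Lambda^{\le y}(\tau)\le2k_B/y,\qquad Ek_B\lesssim y^{3-\gamma}.\tag{18}$$

*Local constancy.* We claim that
$$\lim_{\epsilon\to0}\limsup_nP\big(G_n^\mu\text{ has a jump in }[-\epsilon^2,\epsilon^2]\big)=0.\tag{19}$$
Fix a large $y$ and work on $E_y$. With probability tending to one as $\epsilon\to0$, no interval of length at most $y$ has an endpoint in $[-\epsilon,\epsilon]$. A jump $\tau\in(0,\epsilon^2]$ then forces $S^{>y}([\tau,z))\ge0$ for $\tau<z\le\epsilon$. By (17),
$$\inf_{\epsilon^2\le z\le\epsilon}\xi^{>y}([0,z))\ge\inf_{0\le z\le\epsilon^2}\xi^{>y}([0,z))-Y_y([0,\epsilon))-o_P(1).$$

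Near zero, $z\mapsto\xi^{>y}([0,z])$ is a symmetric Lévy process with Lévy density $|v|^{\gamma-3}1\{|v|<1/y\}$. After scaling time by $\epsilon$ and space by $\epsilon^{1/(2-\gamma)}$, it converges to a symmetric stable process of index $2-\gamma$. Also $Y_y([0,\epsilon))=O_P(\epsilon)=o_P(\epsilon^{1/(2-\gamma)})$. In the limit, the displayed inequality would force the stable process to be nonnegative on $[0,1]$, which has probability zero. Jumps in $[-\epsilon^2,0]$ are excluded in the same way by looking to the left. This proves (19).

By (15) and (19), $G_\gamma^\mu$ is almost surely constant near zero, and under the coupling
$$G_n^\mu(0)\to G_\gamma^\mu(0)\quad\text{in probability}.\tag{20}$$

*Absolute continuity and symmetry.* By stationarity, almost every $z$ lies in an interval on which $G_\gamma$ is constant. For a Lebesgue null set $A$, it follows that
$$P(Z_\gamma\in A)=E\,|\{z\in[0,1]:G_\gamma(z)-z\in A\}|=0.$$
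For symmetry, choose $G^{(m)}$ with no jump at zero or at an observed endpoint. Its reflection is a canonical estimator for the reflected marked process, which has the same law. Hence $Z_\gamma$ and $-Z_\gamma$ have the same law.

*Lower tail bound.* Take $\mu=0$, and let $k$ count the intervals of $\Pi$ contained in $(0,y]$. Then $\int_{(0,y]}\Lambda^{\le y}dG\ge k$. On $E_y$, some $z\in(0,y]$ therefore has $\Lambda^{\le y}(z)\ge k/(2y)$. Take $\tau$ from (18) with $B=(3y,4y]$. The inequality $\Lambda(z)\le\Lambda(\tau)$ and (17) give
$$\frac k{2y}\le\frac{2k_B}y+\sup_{W\subset[0,4y]}|\xi^{>y}(W)|+Y_y([0,4y])+o_P(1).$$
The first three terms on the right are jointly independent of $k$, and their sum has mean $O(y^{2-\gamma})$. The variable $k$ is Poisson with mean comparable to $y^{3-\gamma}$. Thus
$$\liminf_nP(E_y^c)\ge\tfrac12P(k>Cy^{3-\gamma})\ge\exp(-C'y^{3-\gamma}).$$
By (15), monotonicity and stationarity, for large $y$ the left side is at most
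$$\sum_{j\in\mathbb Z}P\Big(|Z_\gamma|>\frac y{40}\big(1+\tfrac{|j|}y\big)^{\gamma/2}\Big)\le Cy\,E\big[|Z_\gamma|^{2/\gamma};\,|Z_\gamma|>y/40\big]\le C'y\,P(|Z_\gamma|>y/40)^{1/2}.$$
This proves the lower bound. ∎

### Proof of Theorem 5

We first record a large-deviation version of Lemmas 2–5 and Theorem 1. Fix a small $\iota>0$, and throughout their statements and proofs replace $\delta$ by
$$\bar\delta:=n^{-(1-\iota)/(3-\gamma)}.$$
In the bounds, replace $1/n$ by $\bar\delta^{3-\gamma}=n^\iota/n$. Also redefine an overwhelming event as one whose complement has probability $O(n^{-k}\exp(-n^\iota))$ for every $k$.

The proofs remain valid, because every probabilistic step is one of the following.

- In (5), we use $\epsilon^2\ge n^\varepsilon|B|\bar\delta^{2-\gamma}$ with $|B|\ge\bar\delta$. The expectation bound still holds, and now $n\epsilon^2\ge n^{\varepsilon+\iota}$.
- In Hoeffding's and Bernstein's inequalities, replacing $1/n$ by $n^\iota/n$ multiplies the exponent by $n^\iota$.
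- Each upper bound on a count is now at least $n^{\varepsilon+\iota}$, if we allow $O_\prec(n^\iota)$ endpoints in each cell of the grid used for (6). The one count bounded from below has mean at least of order $\omega n^\iota$.

The deterministic steps use only (3), which remains true with $\bar\delta$.

In the original rescaled coordinates, put $V:=\bar\delta/\delta=n^{\iota/(3-\gamma)}$. We obtain $G_n^0(0)\prec V$. The bounds in the proof of Lemma 5 worsen by at most a factor $V^C$, with $C$ depending only on $\gamma$. If $\iota$ is small enough, Lemma 5 therefore holds with the new meaning of overwhelming.

Apply this to the canonical estimators, and put $n_j:=m_j^{3-\gamma}$. For small $\iota$, the Poisson tails of their sample sizes and the failure probability in Lemma 6 are smaller than $\exp(-n_j^\iota)$. Repeating the summation that led to (15), we find that for every $\varepsilon>0$ and all large $j$,
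$$P\big(|Z_\gamma|>n_j^{\iota/(3-\gamma)+\varepsilon}\big)\le C\exp(-n_j^\iota/C).$$
The sequence $n_j$ is geometric and $\varepsilon$ is arbitrary. Hence $P(|Z_\gamma|>y)\le\exp(-y^{3-\gamma-o(1)})$. Theorem 4 gives the matching lower bound. ∎

### Proof of Theorem 6

Define the convex function
$$\Psi_n(\mu):=\max_F\{\ell_n(F)+\mu r_n(F(x)-x)\}-\ell_n(F_n).$$
It has $G_n^\mu(0)$ as a subgradient at $\mu$. By (20) at rational $\mu$ and monotonicity of subgradients, $\Psi_n$ converges in probability, uniformly on compact sets, to
$$\Psi(\mu):=\int_0^\mu G_\gamma^v(0)\,dv.$$
Here the integrand is extended monotonically from rational $v$.

The profile log-likelihood of $F(x)$ is finite and concave on $(0,1)$. Hence there is a multiplier $\mu_n$ such that every maximizer under the constraint $F(x)=x$ also maximizes the likelihood with tilt $\mu_n$. Moreover,
$$D_n=-2\Psi_n(\mu_n)=-2\min\Psi_n.$$

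We show that $\mu_n=O_P(1)$, using a lattice argument as in Topkis (1978). For non-decreasing $F$ and $F'$, the increments $(F\vee F')(I)$ and $(F\wedge F')(I)$ lie between $F(I)$ and $F'(I)$ and have the same sum. Concavity of the logarithm gives
$$\ell_n(F\vee F')+\ell_n(F\wedge F')\ge\ell_n(F)+\ell_n(F').$$
Let $F$ be a constrained maximizer, and take $F':=F_n+\Delta$ with $\Delta:=|F_n(x)-x|$. Since $(F\vee F')-\Delta$ is a distribution function, $\ell_n(F\vee F')\le\ell_n(F')$. Thus $F\wedge F'$ is also a constrained maximizer. Arguing in the same way with $F_n-\Delta$, we obtain a constrained maximizer within $\Delta$ of $F_n$ everywhere.

After rescaling, this maximizer is within $O_P(1)$ of $G_n^0$. It therefore satisfies $E_y$ with probability close to one for large $y$. Bounds (17) and (18) apply to it by the last statement of Lemma 3. Choose jumps $\tau\in(-y,0]$ and $\tau'\in(0,y]$ as in (18). The likelihood equations give
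$$\mu_n=\Lambda(\tau')-\Lambda(\tau)=\Lambda^{\le y}(\tau')-\Lambda^{\le y}(\tau)-S^{>y}([\tau,\tau')).$$
By (17) and (18), $\mu_n$ is tight.

Consequently, for large $A$, $\min\Psi_n=\min_{[-A,A]}\Psi_n$ with probability close to one. Passing to the limit on each larger compact set shows that the same holds for $\Psi$. Hence $D_n\xrightarrow{d}\mathbb D_\gamma:=-2\min\Psi<\infty$.

Finally, let $|\mu|\le R^{-5}$. By Lemma 5, the tilted canonical estimator is $R$-admissible both for the tilt $\mu$ and for the tilt zero. By (15) and continuity of $G_\gamma$ at zero, $G_\gamma^\mu(0)\to Z_\gamma$ in probability as $\mu\to0$. Thus $\Psi'(0)=Z_\gamma$, which is almost surely nonzero. Since $\Psi(0)=0$, we conclude that $\mathbb D_\gamma>0$. ∎

### Proof of Theorem 7

Let $v(t):=\delta\,\eta((t-x)/\delta)/(2\|\eta'\|_\infty)$, with $\eta$ chosen so that $\eta(0)>0$, and put $F_{1,n}:=F_0+v$. The likelihood ratio for one subject is $1+v(I)/|I|$, whether or not all inspection times are recorded. The corresponding chi-squared divergence is
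$$\int\frac{v(I)^2}{|I|}\,d\nu\lesssim\delta\int_0^1\min(y,\delta)^2y^{-1-\gamma}\,dy+\delta^3\lesssim\delta^{3-\gamma}=\frac1n.$$
The divergence between the two $n$-fold product laws is therefore bounded, so the sum of the error probabilities of any test between them is bounded away from zero. Since $r_nv(x)$ is a positive constant, the result follows by taking $\epsilon<r_nv(x)/2$. ∎
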